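\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\Cen}{\mathbf{C}}
\newcommand{\PSL}{\mathrm{PSL}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{remark}{Remark}

\begin{document}

\title[Factorizations with prescribed factors]{Factorizations of Infinite Simple Groups\\ with Prescribed Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The factorizations of finite simple groups have been classified, and their factors are severely restricted. We prove that for infinite simple groups the factors can be prescribed. Given countably many countable groups $H_i$, each subject to a mild condition on equations of length at most three, we construct a simple group $G$ in which every $H_i$ is maximal and $G=H_iH_j$ is an exact factorization whenever $i\neq j$. Consequently, every countable group embeds in a simple group that is a product of two polycyclic groups $\bbZ^2\rtimes\bbZ$, and also a product of two Tarski monsters. Thus a product of two polycyclic groups need not be polycyclic-by-finite, and the maximal condition, the minimal condition and finiteness of rank all fail to pass from the factors to the product. This settles Problems~7.54 and~7.56 of the Kourovka Notebook, due to N.~S.~Chernikov and Amberg.
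\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

A group $G$ has a \emph{factorization} with \emph{factors} $A$ and $B$ if these are subgroups such that $G=AB$. The factorization is \emph{exact} if moreover $A\cap B=1$. The basic question of the subject is how far the factors control the group. This paper answers the following classical instances of that question. Here a group has \emph{finite rank} if there is a bound on the number of generators needed for its finitely generated subgroups.

\begin{problem}\label{PrbMain}
Let $G=AB$.
\begin{enumerate}[{\rm(a)}]
\item If $A$ and $B$ are polycyclic, is $G$ polycyclic-by-finite?
\item If $A$ and $B$ satisfy the maximal (respectively, minimal) condition on subgroups, does $G$?
\item If $A$ and $B$ have finite rank, does $G$?
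\end{enumerate}
\end{problem}

Part~(b) is due to Amberg. It entered the Kourovka Notebook in 1980, together with part~(c), through N.~S.~Chernikov~\cite[Problems~7.56 and~7.54]{Kourovka}. The evidence has pointed towards positive answers. It\^o~\cite{Ito} proved in 1955 that every product of two abelian groups is metabelian. When $G$ is solvable, part~(a) holds by the theorem of Lennox and Roseblade~\cite{LR} and Zaitsev~\cite{Zaitsev}, and parts~(b) and~(c) hold as well; see~\cite{Wilson} and the monograph~\cite{AFG}. To our knowledge, no part of Problem~\ref{PrbMain} had been decided for general $G$.

Among finite groups, the control exerted by the factors reaches well beyond the solvable case. The maximal factorizations of finite simple groups were determined by Liebeck, Praeger and Saxl~\cite{LPS1990}, and the classification of all factorizations, which Wielandt had asked for, was recently completed by Guralnick, Li, Wang and Xia~\cite{GLWX}. For example, a product of two solvable groups is a finite nonabelian simple group only if it is $\PSL_2(q)$ or one of finitely many others~\cite{Kazarin1986}. In a group $G$ of Lie type and large rank, one of the factors has order $|G|^{1-o(1)}$~\cite[Corollary~1.4]{GLWX}.

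Our main result, Theorem~\ref{ThmMain}, shows that this control disappears for infinite simple groups. We need one definition to state it.

\begin{definition}\label{DefFlexible}
A \emph{short equation} over a group $H$ is an equation in one unknown $x$ of the form
\[
x^{\varepsilon_1}f_1\cdots x^{\varepsilon_d}f_d=1\qquad(1\leqslant d\leqslant3,\ \ \varepsilon_t=\pm1,\ \ f_t\in H),
\]
where $f_t\neq1$ whenever $\varepsilon_t\neq\varepsilon_{t+1}$, subscripts being read modulo $d$. We call $H$ \emph{flexible} if, for every finite set of short equations, some element of $H$ satisfies none of them.
\end{definition}

\begin{theorem}\label{ThmMain}
Let $(H_i)_{i\in I}$ be a finite or countably infinite family of countable flexible groups. Then there is a simple group $G$ containing every $H_i$ as a maximal subgroup such that
\[
G=H_iH_j\ \text{ and }\ H_i\cap H_j=1\ \text{ for all distinct }i,j\in I.
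\]
\end{theorem}

\begin{remark}
The family may contain isomorphic groups. By Theorem~\ref{ThmFlexible}, a group is flexible if it maps onto $\bbZ$ and all its nontrivial conjugacy classes are infinite. This applies to the polycyclic group
\begin{equation}\label{EqnP}
P=\bbZ^2\rtimes_\theta\bbZ,\ \text{ where }\ \theta=\begin{pmatrix}2&1\\1&1\end{pmatrix}.
\end{equation}
The same theorem shows that \emph{Tarski monsters} are flexible. These are the infinite groups whose nontrivial proper subgroups all have the same prime order.
\end{remark}

The group $P$ is metabelian, satisfies the maximal condition and has rank at most $3$, while a Tarski monster satisfies both the maximal and the minimal condition. Nevertheless, products of these groups may contain any countable group.

\begin{corollary}\label{CorProblem}
Every countable group embeds in a finitely generated simple group that has an exact factorization into two copies of $P$ and an exact factorization into two Tarski monsters. All the questions in Problem~$\ref{PrbMain}$ have negative answers.
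\end{corollary}

A finite group $G=AB=BC=CA$ with solvable $A$, $B$ and $C$ is solvable~\cite{Kazarin1991}. This also fails for infinite groups, even with polycyclic factors.

\begin{corollary}\label{CorTriple}
There are $2^{\aleph_0}$ pairwise non-isomorphic simple groups $G$ with exact factorizations $G=AB=BC=CA$ such that $A\cong B\cong C\cong P$. Each of them has elements $g_1,\dots,g_6$ for which $(n_1,\dots,n_6)\mapsto g_1^{n_1}\cdots g_6^{n_6}$ is a bijection from $\bbZ^6$ to $G$.
\end{corollary}

An exact factorization with a maximal factor amounts to a regular subgroup in a primitive action. For finite almost simple groups these are classified in~\cite{LPS2010}. In this language Theorem~\ref{ThmMain} gives the following.

\begin{corollary}\label{CorRegular}
Let $H,R_1,R_2,\dots$ be countable flexible groups. Then some simple primitive permutation group with point stabilizer $H$ contains every $R_i$ as a regular subgroup.
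\end{corollary}

Section~\ref{SecPre} discusses earlier work and outlines the method. Section~\ref{SecFlexible} provides the flexible groups that we need, Section~\ref{SecConstruction} constructs the factorizations, and Section~\ref{SecSimple} deduces the results stated above.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries, strategy, and remarks}\label{SecPre}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Remarks on the main theorem}

Some hypothesis on the factors is necessary: by It\^o's theorem, the two metabelian factors in Corollary~\ref{CorProblem} cannot be replaced by two abelian ones.

The equations $xf_1x^{-1}f_2=1$ show that all nontrivial conjugacy classes of a flexible group are infinite. We do not know whether the converse holds for infinite groups. In particular, our method says nothing about nilpotent factors, for which see the recent preprint~\cite{Nilpotent}.

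A maximal subgroup of a nonabelian simple group is self-normalizing. Hence any two countable perfect flexible groups are the factors of a biperfect triple, in the sense of~\cite{GLWX}, whose product is simple. The only finite simple group with such a factorization is $\mathrm{M}_{24}$~\cite{LWX}.

\subsection{Remarks on earlier work}

The closest negative result that we know is Suchkov's non-periodic product of two periodic groups~\cite{Suchkov}. Burger and Mozes~\cite{BM} constructed simple groups that are exact products of two free groups. Muranov~\cite{Muranov2005,Muranov2007} constructed infinite simple groups that are products of finitely many cyclic subgroups, and also such groups with unique normal forms as in Corollary~\ref{CorTriple}. He imposes relations $g=g_1^{n_1}\cdots g_k^{n_k}$ with $k$ large, so that small cancellation is available. Our relations $g=ab$ have only two new syllables.

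Building a group by adding generic relations one at a time is the method of Ol'shanskii~\cite{Olshanskii}; see also~\cite{Osin2010}. Cancelling pairs of cells and counting with the Euler characteristic are standard devices~\cite{BP,LS}. The inequality~(T3) in Definition~\ref{DefTame} is modelled on Osin's bound for isolated components in relatively hyperbolic groups~\cite{Osin2006}, and on the bounds of Agol~\cite{Agol} and Lackenby~\cite{Lackenby} for cusp lengths of surfaces. Our use of it resembles Dehn filling~\cite{GM,Osin2007}. However, we do not show that our intermediate groups are relatively hyperbolic, and we use no theorem from that theory.

\subsection{Quoted results}

Apart from elementary topology and standard facts on free products and generators, the proofs use the next three results.

\begin{lemma}[B.~H.~Neumann~\cite{Neumann}]\label{LemNeumann}
No group is the union of finitely many cosets of subgroups of infinite index.
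\end{lemma}

\begin{lemma}[Product Ramsey theorem~{\cite[\S5.1]{GRS}}]\label{LemRamsey}
For all positive integers $n$ and $k$ and every sufficiently large finite set $U$, each colouring of $U^3$ with $k$ colours is constant on some $U_1\times U_2\times U_3$ with $|U_1|=|U_2|=|U_3|=n$.
\end{lemma}

\begin{theorem}[Ol'shanskii~{\cite[Theorem~28.1]{Olshanskii}}]\label{ThmTarski}
For every sufficiently large prime $p$ there is an infinite simple $2$-generator group whose nontrivial proper subgroups all have order $p$.
\end{theorem}

\subsection{Outline of the approach}

We start from the free product of the groups $H_i$. Whenever $A$ and $B$ are two members of the family and $g\notin AB$, we impose a relation $g=ab$, where $a\in A$ and $b\in B$ satisfy no short equation with small coefficients. We must show that the groups $H_i$ stay embedded and do not come to intersect.

A consequence of the new relation is recorded by a planar surface containing some rectangles, each with ends labelled $a$ and $b$ and sides labelled $1$ and $g$. We regard these rectangles as the \emph{edges} of a bipartite graph. Its vertices are relations in $A$ or $B$, and its faces are relations of the previous group. As $g\notin AB$, a disc face bounded by rectangles has at least four sides. By flexibility, a vertex has degree at least four unless a long coefficient occurs at it. An inductive inequality shows that long coefficients occur only in large faces, and sparsely there. Euler's formula then prevents any collapse, and it also yields the same kind of inequality for the new group.

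Simplicity and maximality need no further relations. They follow formally once three Tarski monsters have been added to the family.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Flexible groups}\label{SecFlexible}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

This section gives two sufficient conditions for flexibility.

\begin{theorem}\label{ThmFlexible}
A group $H$ is flexible if one of the following holds:
\begin{enumerate}[{\rm(a)}]
\item $H$ maps onto $\bbZ$, and every nontrivial conjugacy class of $H$ is infinite;
\item $H$ is infinite, and there is an integer $n$ such that $|\Cen_H(h)|\leqslant n$ for all $h\neq1$.
\end{enumerate}
\end{theorem}

\subsection{Examples}

\begin{example}\label{ExP}
The group $P$ in~\eqref{EqnP} satisfies~(a). Indeed, $1-\theta^k$ is injective on $\bbZ^2$ for every $k\neq0$. Hence a nontrivial element of $\bbZ^2$ has infinitely many conjugates under $\bbZ$, and an element outside $\bbZ^2$ has infinitely many conjugates under $\bbZ^2$.
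\end{example}

\begin{example}\label{ExFree}
For every group $C$, the free product $C*\bbZ*\bbZ$ satisfies~(a).
\end{example}

\begin{example}\label{ExTarski}
The Tarski monsters of Theorem~\ref{ThmTarski} satisfy~(b) with $n=p$.
\end{example}

\subsection{Proof of Theorem~\ref{ThmFlexible}}

First assume~(a), and let $N$ be the kernel of an epimorphism $H\to\bbZ$. If a short equation has $\varepsilon_1+\dots+\varepsilon_d\neq0$, then its solutions lie in one coset of $N$. Otherwise it is equivalent to an equation $xf_1x^{-1}f_2=1$ with $f_1\neq1$, and its solutions lie in one coset of $\Cen_H(f_1)$. All these subgroups have infinite index, so $H$ is flexible by Lemma~\ref{LemNeumann}.

Next assume~(b). Then
\begin{equation}\label{EqnConj}
\text{at most $n$ elements conjugate a given $h\neq1$ to a given $h'$.}
\end{equation}
Suppose that every element of $H$ satisfies one of finitely many short equations. Colour each $(t,u,v,w)\in H^4$ by one of these equations that is satisfied by $tuvw$. Fix a large finite subset $U$ of $H$, and apply Lemma~\ref{LemRamsey} to $U^3\times\{w\}$ for each $w\in H$. There are only finitely many possible outcomes, so one of them occurs for infinitely many $w$. We obtain sets $U_1,U_2,U_3$ of size $n+1$, an infinite set $U_4$, and a single short equation that holds throughout $U_1U_2U_3U_4$.

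Equations with $d=1$, and those with $d=2$ and $\varepsilon_1\neq\varepsilon_2$, have finitely many solutions. Up to inversion and cyclic permutation, two cases remain.

\textsf{Case 1:} the equation is $xf_1xf_2=1$ or $xf_1xf_2x^{-1}f_3=1$.
For $x=yw$ it can be rewritten as
\[
\lambda(y)\cdot wf_1\cdot y\cdot\rho(w)=1,
\]
where $(\lambda(y),\rho(w))$ is $(y,\,wf_2)$ or $(y^{-1}f_3y,\,wf_2w^{-1})$, respectively. Take distinct $y,y'\in U_1U_2U_3$. Eliminating $\rho(w)$ gives
\[
(wf_1)\,yy'^{-1}\,(wf_1)^{-1}=\lambda(y)^{-1}\lambda(y')\ \text{ for all }w\in U_4,
\]
which contradicts~\eqref{EqnConj}.

\textsf{Case 2:} the equation is $xf_1xf_2xf_3=1$.
For $x=tuvw$ it reads
\begin{equation}\label{EqnCubic}
tuv=(uvwf_3)^{-1}(vwf_2t)^{-1}(wf_1tu)^{-1}.
\end{equation}
Fix distinct $t,t'\in U_1$, distinct $u_0,u_1\in U_2$, and $v\in U_3$. As $|U_3|>n$, there exists $v'\in U_3$ such that $z=u_0vv'^{-1}u_0^{-1}$ does not commute with $t^{-1}t'$. Put
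\begin{align*}
Q(u)&=(tuv)(tuv')^{-1}(t'uv')(t'uv)^{-1},\\
Q'(w)&=(vwf_2t)^{-1}(v'wf_2t)(v'wf_2t')^{-1}(vwf_2t').
\end{align*}
Then $Q(u_0)=tzt^{-1}t'z^{-1}t'^{-1}\neq1$. Substituting~\eqref{EqnCubic} into the four factors of $Q(u)$, we find
\[
Q(u)=(uvwf_3)^{-1}Q'(w)(uvwf_3)\ \text{ for all }u\in U_2\text{ and }w\in U_4.
\]
Hence, for each $w\in U_4$, the element $k=(vwf_3)^{-1}u_1^{-1}u_0(vwf_3)$ satisfies $kQ(u_0)k^{-1}=Q(u_1)$. By~\eqref{EqnConj} there are at most $n$ possibilities for $k$, and each of them arises from at most $n$ elements $w$. Thus $|U_4|\leqslant n^2$, a contradiction. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Constructing exact factorizations}\label{SecConstruction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section $(H_i)_{i\in I}$ is a countable family of countable flexible groups, with $|I|\geqslant2$. We prove the following result.

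\begin{theorem}\label{ThmExact}
There is a group $G$ containing the groups $H_i$ such that $G=H_iH_j$ and $H_i\cap H_j=1$ for all distinct $i,j\in I$.
\end{theorem}

The inductive hypothesis is formulated in Subsection~\ref{SecSetup} and verified for the free product in Subsection~\ref{SecFree}. The inductive step occupies Subsections~\ref{SecStep}--\ref{SecStepProof}, and the proof is finished in Subsection~\ref{SecExactProof}.

\subsection{Setup}\label{SecSetup}

On each $H_i$ fix a function $\ell$ with nonnegative integer values such that
\[
\ell(1)=0,\quad\ell(h^{-1})=\ell(h),\quad\ell(hh')\leqslant\ell(h)+\ell(h'),
\]
and such that $\{h\in H_i\mid\ell(h)\leqslant M\}$ is finite for every $M$. For instance, list $H_i$ as $h_1,h_2,\dots$, give the letters $h_k^{\pm1}$ weight $k$, and let $\ell(h)$ be the least weight of a word representing $h$.

Let $Z_i$ be a connected CW complex with a vertex $p_i$ such that $\pi_1(Z_i,p_i)=H_i$, and let $Z$ be the disjoint union of the $Z_i$. Form $X_0$ from $Z$ by joining a new vertex $p$ to each $p_i$ by an edge $e_i$. A \emph{model} is a complex $X$ obtained from $X_0$ by attaching finitely many $2$-cells, and we write $G(X)=\pi_1(X,p)$. Thus $G(X_0)$ is the free product of the $H_i$, and $G(X)$ is a quotient of it.

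By means of the edges $e_i$ and $e_j$, a path from $p_i$ to $p_j$ represents an element of $G(X)$. For $i\neq j$, the homotopy class of such a path relative to its endpoints is called a \emph{route}. We identify a route with its reverse.

\begin{definition}\label{DefDiagram}
A \emph{diagram} over a model $X$ is a compact connected planar surface $\Sigma$ with nonempty boundary, together with a continuous map $\varphi\colon\Sigma\to X$, such that each boundary circle is of one of two kinds:
\begin{itemize}
\item it is a \emph{cusp}, and is mapped into some $Z_i$;
\item it is divided into arcs that are alternately \emph{corners} and \emph{sides}, where a corner is mapped to a loop in some $Z_i$ based at $p_i$, and a side is mapped to a path joining two distinct points $p_i$ and $p_j$.
\end{itemize}
A \emph{chord} is a properly embedded arc in $\Sigma$, with one end in the interior of a corner and the other in the interior of a corner or on a cusp, whose image is homotopic in $X$, relative to its endpoints, to a path in $Z$. A chord is \emph{trivial} if its union with a subarc of a corner bounds a disc in $\Sigma$. The diagram is \emph{reduced} if all its chords are trivial.
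\end{definition}

Let $n(\Sigma)$ be the number of boundary circles, so that $\chi(\Sigma)=2-n(\Sigma)$. The numbers of corners and of sides are equal. An oriented corner represents an element of some $H_i$, called its \emph{label}. The \emph{length} of the corner is the value of $\ell$ on its label, and $\ell(\Sigma)$ denotes the sum of the lengths of all corners. For a function $\omega$ on routes, $\omega(\Sigma)$ denotes the sum of its values on the sides of $\Sigma$.

\begin{definition}\label{DefTame}
A model $X$ is \emph{tame} if the following hold:
\begin{enumerate}[{\rm(T1)}]
\item each natural map $H_i\to G(X)$ is injective;
\item $H_i\cap xH_jx^{-1}=1$ for all $x\in G(X)$ and all $i\neq j$;
\item there are a constant $c\geqslant1$ and a nonnegative real function $\omega$ on the routes of $X$ such that $\ell(\Sigma)\leqslant\omega(\Sigma)+c\,n(\Sigma)$ for every reduced diagram $\Sigma$ over $X$.
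\end{enumerate}
\end{definition}

We shall modify $\varphi$ in two ways: by a homotopy that is fixed on the corners and cusps, or by redefining it inside an embedded disc in the interior of $\Sigma$. Maps related by a sequence of such modifications are called \emph{equivalent}. A path with endpoints on corners or cusps can be pushed off any interior disc, so the homotopy class of its image is the same for equivalent maps. Hence equivalent maps have the same labels, routes and chords.

\begin{lemma}\label{LemCorner}
Let $\Sigma$ be a reduced diagram, and let $\Pi$ be a compact connected subsurface of $\Sigma$ that contains a corner $\kappa$ and is mapped into $Z_i\cup e_i$ for some $i$. Then the following statements hold.
\begin{enumerate}[{\rm(a)}]
\item $\Pi$ contains no cusp and no corner other than $\kappa$.
\item Each boundary circle of $\Pi$ not containing $\kappa$ bounds a disc in the interior of $\Sigma$, and the interior of this disc is disjoint from $\Pi$.
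\end{enumerate}
\end{lemma}

\begin{proof}
An arc through $\Pi$ from $\kappa$ to a cusp or to another corner would be a nontrivial chord. This gives~(a).

Let $\zeta$ be a boundary circle as in~(b). Choose an arc $\delta$ in $\Pi$, joining the endpoints of a subarc $\kappa'$ of the interior of $\kappa$, such that $\delta\cup\kappa'$ and $\zeta$ bound an annulus in $\Pi$. Then $\delta$ is a chord, so $\delta\cup\kappa'$ bounds a disc $D$ in $\Sigma$. This disc contains the annulus and meets $\partial\Sigma$ only in $\kappa'$. The closure of the complement of the annulus in $D$ is the required disc.
\end{proof}

\subsection{The free product}\label{SecFree}

\begin{lemma}\label{LemFree}
The model $X_0$ is tame.
\end{lemma}

\begin{proof}
Conditions~(T1) and~(T2) are standard properties of free products. Represent each route by a concatenation of edges $e_i^{\pm1}$ and based loops in the complexes $Z_i$, and let $\omega$ be the sum of the values of $\ell$ on these loops.

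Let $\Sigma$ be a reduced diagram. After passing to an equivalent map, we may assume that the sides are mapped to the chosen representatives and that $\varphi$ is transverse to the midpoints of the edges $e_i$. The preimage $\Lambda$ of the set of midpoints is then a compact properly embedded $1$-manifold. Choose such a map for which $\Lambda$ has as few components as possible. No circle of $\Lambda$ bounds a disc in $\Sigma$, for otherwise we could remove it by redefining $\varphi$ on a slightly larger disc.

Let $\kappa$ be a corner mapped into $Z_i$, and let $\Pi$ be the closure of the component of $\Sigma\setminus\Lambda$ that contains it. Then $\varphi(\Pi)\subseteq Z_i\cup e_i$. By Lemma~\ref{LemCorner}, $\Pi$ is a disc containing no other corner. Reading around $\partial\Pi$ expresses the label of $\kappa$ as a product of those loops in the sides that lie on $\partial\Pi$. Distinct corners use distinct occurrences of loops, and so $\ell(\Sigma)\leqslant\omega(\Sigma)$.
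\end{proof}

\subsection{Adding a relation}\label{SecStep}

The inductive step is the next proposition.

\begin{proposition}\label{PropStep}
Let $X$ be a tame model, let $A=H_i$ and $B=H_j$ with $i\neq j$, and let $g\in G(X)\setminus AB$. Then there are $a\in A$ and $b\in B$, and a tame model $Y$ obtained from $X$ by attaching one $2$-cell, such that $g=ab$ in $G(Y)$.
\end{proposition}

We first define $Y$. Let $\tau$ be the path from $p_i$ to $p_j$ along $e_i$ and $e_j$, and let $\gamma$ be an edge path in $X$ from $p_i$ to $p_j$ that represents $g$. Take $c$ and $\omega$ as in~(T3) for $X$, and increase $c$ so that $c\geqslant\omega(\tau)$ and $c\geqslant\omega(\gamma)$. Call an element $f$ of $A$ or $B$ \emph{long} if $\ell(f)>28c$.

Only finitely many elements of $A$ and $B$ are not long. By flexibility we can therefore choose $a\in A$ and $b\in B$ such that
\begin{equation}\label{EqnChoice}
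\parbox{0.8\textwidth}{every short equation over $A$ satisfied by $a$, and every short equation over $B$ satisfied by $b$, has a long coefficient.}
\end{equation}
Let $\alpha$ and $\beta$ be based edge loops in $Z_i$ and $Z_j$ representing $a$ and $b$. Form $Y$ by attaching to $X$ a rectangle $R$ whose four boundary arcs run along
\[
\alpha,\quad\tau,\quad\beta,\quad\gamma^{-1}.
\]
Then $g=ab$ in $G(Y)$. We call the arcs $\alpha$ and $\beta$ the \emph{ends} of $R$, and the other two arcs its \emph{sides} of \emph{type} $\tau$ and \emph{type} $\gamma$. It remains to prove that $Y$ is tame.

\subsection{Faces and vertices}\label{SecFaces}

Let $\Sigma$ be a diagram over $Y$, not necessarily reduced, whose boundary is mapped into $X$. Its sides, corners and cusps will be called \emph{outer}. Let $s$ be the number of outer sides, and let $W$ be the sum of the values of $\omega$ on them, regarded as routes of $X$.

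By transversality at the centre of $R$, a homotopy fixed on $\partial\Sigma$ brings $\varphi$ into the following form. There are disjoint closed discs $R_1,\dots,R_m$ in the interior of $\Sigma$, called \emph{rectangles}, on each of which $\varphi$ is a homeomorphism onto $R$ followed by the characteristic map of the new cell. The complement $\Sigma^\circ$ of their interiors is mapped into $X$. Among all equivalent maps of this form with the given restriction to $\partial\Sigma$, \emph{we choose one with $m$ minimal.}

The surface $\Sigma^\circ$ is a diagram over $X$, in which the ends of the rectangles are corners. The $2m$ sides of the rectangles are called \emph{inner sides}. For the rest of this subsection and the next, assume that $s+m>0$, so that $\Sigma^\circ$ has a side.

\begin{lemma}\label{LemSplit}
After a homotopy of $\varphi|_{\Sigma^\circ}$ in $X$ that is fixed on $\partial\Sigma^\circ$, there is a compact subsurface $N$ of $\Sigma^\circ$ with the following properties:
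\begin{enumerate}[{\rm(a)}]
\item $\varphi(N)\subseteq Z$, the intersection $N\cap\partial\Sigma^\circ$ is the union of the corners and cusps of $\Sigma^\circ$, and every component of $N$ meets $\partial\Sigma^\circ$;
\item each component $\Phi$ of the closure of $\Sigma^\circ\setminus N$ is a reduced diagram over $X$, whose sides are sides of $\Sigma^\circ$ and whose corners and cusps are the components of $\Phi\cap N$;
\item no such component $\Phi$ is a disc without sides.
\end{enumerate}
\end{lemma}

\begin{proof}
Begin with a thin collar along each cusp of $\Sigma^\circ$, and a thin disc along each corner, bounded by that corner and an interior arc with the same endpoints. After a homotopy these are mapped into $Z$. Their union $N$ has all the required properties, except that the unique component $\Phi$ need not be reduced.

Suppose that some $\Phi$ has a nontrivial chord $\delta$. After a homotopy fixed on $\partial\Phi$, a narrow band around $\delta$ is mapped into $Z$. Add this band to $N$, thereby cutting $\Phi$ along $\delta$. If this produced a disc without sides, then that disc would be bounded by $\delta$ and a subarc of a corner, and $\delta$ would be trivial. Hence~(a) and~(c) persist.

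The cut raises the total Euler characteristic of the complementary components by $1$, and a component without sides has $\chi\leqslant0$. Therefore the sum of $\chi(\Phi)$ over the components with sides increases by at least $1$. This sum is at most $s+2m$, so the process stops.
\end{proof}

We call the components of $N$ \emph{vertices}, and the diagrams $\Phi$ \emph{faces}. Each of the $s+2m$ sides of $\Sigma^\circ$ belongs to exactly one face. Hence the faces have $s+2m$ corners altogether, and each of these lies on the boundary of exactly one vertex.

\begin{lemma}\label{LemCancel}
A corner of a face that lies between two inner sides of the same type has a nontrivial label.
\end{lemma}

\begin{proof}
Let $\kappa$ be such a corner, and suppose that its label is $1$. The two sides belong to distinct rectangles, as a rectangle has only one side of each type. The two endpoints of $\kappa$ correspond to the same point of $\partial R$. In going around the face we traverse one of the two sides towards that point and the other away from it, so the two rectangles are mapped to $R$ with opposite orientations.

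Let $D$ be a small disc neighbourhood of the union of $\kappa$ and the two rectangles. Since $\varphi|_\kappa$ is null-homotopic in $Z$, the loop $\varphi|_{\partial D}$ is homotopic in $X$ to the attaching loop of $R$ followed by its inverse. We can therefore redefine $\varphi$ on $D$ so that $\varphi(D)\subseteq X$. This contradicts the minimality of $m$.
\end{proof}

\begin{lemma}\label{LemFour}
If a face is a disc and has no outer side, then its number of sides is even and at least~$4$.
\end{lemma}

\begin{proof}
The number of sides is positive by Lemma~\ref{LemSplit}(c). It is even because the corners are mapped alternately into $Z_i$ and $Z_j$. Suppose that it is $2$. Then the boundary of the face gives a relation $fxhy^{-1}=1$ in $G(X)$, where $f\in A$ and $h\in B$ label the corners and $x,y\in\{1,g\}$ are represented by the sides.

If the sides have different types, then $g\in AB$, contrary to our hypothesis. If they have the same type, then $f\in A\cap xBx^{-1}$, so $f=1$ by~(T1) and~(T2) for $X$. This contradicts Lemma~\ref{LemCancel}.
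\end{proof}

For a vertex $\Pi$, let $d(\Pi)$ be the number of ends of rectangles, and $k(\Pi)$ the number of outer corners, contained in $\Pi$. Call $\Pi$ \emph{bad} if it is a disc with $k(\Pi)=0$ and $d(\Pi)\leqslant3$, and \emph{good} otherwise.

\begin{lemma}\label{LemBad}
The boundary of a bad vertex contains a corner of a face with a long label.
\end{lemma}

\begin{proof}
Let $\Pi$ be bad, and put $d=d(\Pi)$. The disc $\Pi$ contains no outer cusp, since otherwise it would be all of $\Sigma$. Hence $1\leqslant d\leqslant3$ by Lemma~\ref{LemSplit}(a), and $\partial\Pi$ consists alternately of $d$ ends of rectangles and $d$ corners of faces.

Suppose that $\varphi(\Pi)\subseteq Z_i$; the argument for $Z_j$ is the same. Reading around $\partial\Pi$ gives a relation
\[
a^{\varepsilon_1}f_1\cdots a^{\varepsilon_d}f_d=1
\]
in $A$, where the $f_t$ label the corners. If $\varepsilon_t\neq\varepsilon_{t+1}$, then both endpoints of the $t$th corner correspond to the same endpoint of the end $\alpha$ of $R$. This corner thus lies between two sides of the same type, and $f_t\neq1$ by Lemma~\ref{LemCancel}. So $a$ satisfies a short equation with coefficients $f_1,\dots,f_d$, and the lemma follows from~\eqref{EqnChoice}.
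\end{proof}

\subsection{Counting}\label{SecCount}

For a face $\Phi$, let $r(\Phi)$ and $o(\Phi)$ be its numbers of inner and outer sides. For faces $\Phi$ and vertices $\Pi$, define
\[
\mu(\Phi)=\tfrac14r(\Phi)+2\,o(\Phi)-\chi(\Phi)\quad\text{and}\quad\nu(\Pi)=\tfrac14d(\Pi)+k(\Pi)-\chi(\Pi),
\]
and put $S=\sum_\Phi\mu(\Phi)$. Note that $\nu(\Pi)\geqslant0$ if $\Pi$ is good, while $\nu(\Pi)\geqslant-1$ if $\Pi$ is bad.

The faces meet $N$ in $s+2m$ disjoint arcs and some circles, and $\chi(\Sigma)=\chi(\Sigma^\circ)+m$. Hence
\[
\chi(\Sigma)=\sum_\Phi\chi(\Phi)+\sum_\Pi\chi(\Pi)-s-m.
\]
Since $\sum r(\Phi)=\sum d(\Pi)=2m$ and $\sum o(\Phi)=\sum k(\Pi)=s$, this can be written as
\begin{equation}\label{EqnEuler}
S+\sum_\Pi\nu(\Pi)=2s-\chi(\Sigma).
\end{equation}

Call a face \emph{flat} if it is a disc with four inner sides and no outer side. Let $W(\Phi)$ be the sum of the values of $\omega$ on the outer sides of $\Phi$, so that $\sum_\Phi W(\Phi)=W$.

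\begin{lemma}\label{LemFaces}
For a face $\Phi$, the following statements hold.
\begin{enumerate}[{\rm(a)}]
\item If $\Phi$ is flat, then $\mu(\Phi)=0$ and $\ell(\Phi)\leqslant5c$.
\item If $\Phi$ is not flat, then $\mu(\Phi)\geqslant0$ and $\ell(\Phi)\leqslant14c\,\mu(\Phi)+W(\Phi)$. If in addition $\Phi$ has a side, then $\mu(\Phi)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $r=r(\Phi)$, $o=o(\Phi)$, $n=n(\Phi)$ and $\mu=\mu(\Phi)=r/4+2o+n-2$. As $\Phi$ is a reduced diagram over $X$, condition~(T3) and the choice of $c$ give
\begin{equation}\label{EqnFace}
\ell(\Phi)\leqslant c(r+n)+W(\Phi).
\end{equation}
Part~(a) follows. If $\Phi$ has no sides, then $\ell(\Phi)=0$, and $\mu\geqslant0$ by Lemma~\ref{LemSplit}(c).

For the remaining faces it suffices, by~\eqref{EqnFace}, to show that $r+n\leqslant14\mu$.
\begin{itemize}
\item If $o\geqslant1$, then $\mu\geqslant r/4+n$, and so $r+n\leqslant4\mu$.
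\item If $o=0$ and $n=1$, then $r\geqslant6$ by Lemma~\ref{LemFour}, and so $14\mu=7r/2-14\geqslant r+1$.
\item If $o=0$ and $n\geqslant2$, then $r\geqslant2$, and so $14\mu=7r/2+14(n-2)\geqslant r+n$.\qedhere
\end{itemize}
\end{proof}

We can now prove the main estimate. Every term on its left-hand side is nonnegative.

\begin{lemma}\label{LemMain}
We have
\[
\tfrac12S+\sum_{\Pi\text{ good}}\nu(\Pi)\leqslant2s-\chi(\Sigma)+W.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{LemFaces}, no corner of a flat face has a long label, and the corners of the other faces have total length at most $14cS+W$. Lemma~\ref{LemBad} then shows that the number of bad vertices is at most
\[
\frac{14cS+W}{28c}\leqslant\frac{S}{2}+W.
\]
Each bad vertex contributes at least $-1$ to~\eqref{EqnEuler}, and the result follows.
\end{proof}

\subsection{Proof of Proposition~\ref{PropStep}}\label{SecStepProof}

We verify the three conditions of Definition~\ref{DefTame} for $Y$ in turn.

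\textsf{Condition}~(T1). Suppose that a nontrivial element of some $H_l$ becomes trivial in $G(Y)$. Then there is a diagram $\Sigma$ over $Y$ that is a disc, bounded by a cusp representing this element. Here $s=W=0$, and $m>0$ because $X$ satisfies~(T1). Lemma~\ref{LemMain} gives $0\leqslant-\chi(\Sigma)=-1$, which is absurd.

\textsf{Condition}~(T2). Suppose that a nontrivial element of $H_l$ is conjugate in $G(Y)$ to an element of $H_{l'}$, where $l\neq l'$. Then there is a diagram $\Sigma$ over $Y$ that is an annulus, bounded by two cusps representing these elements. Again $s=W=0$, and $m>0$ because $X$ is tame.

As $\chi(\Sigma)=0$, Lemma~\ref{LemMain} shows that $\mu$ vanishes on all faces and $\nu$ vanishes on all good vertices. Therefore every face with a side is flat, and every vertex $\Pi$ with $d(\Pi)>0$ is a disc. Let $\Sigma'$ be the union of the rectangles, the flat faces and the vertices with $d(\Pi)>0$. Every boundary arc of one of these discs is shared with another of them. So $\Sigma'$ is a nonempty closed surface contained in an annulus, which is impossible.

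\textsf{Condition}~(T3). For each route $\sigma$ of $Y$, choose a path $\widetilde{\sigma}$ in $X$ that represents it. Let $\Sigma$ be a reduced diagram over $Y$. If it has no sides, then $\ell(\Sigma)=0$, so assume that $s>0$. After a homotopy, we may assume that the sides are mapped to the chosen paths. Now decompose $\Sigma$ as in Subsection~\ref{SecFaces}. This only replaces $\varphi$ by an equivalent map, so $\Sigma$ remains reduced.

Let $\kappa$ be an outer corner, and let $\Pi_\kappa$ be the vertex containing it. By Lemma~\ref{LemCorner}(a) we have $k(\Pi_\kappa)=1$. We claim that $\Pi_\kappa$ is a disc. If not, then by Lemma~\ref{LemCorner}(b) some boundary circle $\zeta$ of $\Pi_\kappa$ bounds a disc $D$ in the interior of $\Sigma$, on the side away from $\Pi_\kappa$. This disc is a union of rectangles, faces and vertices.

If $D$ contains no rectangle, then it contains no vertex by Lemma~\ref{LemSplit}(a). It is then a face without sides, contrary to Lemma~\ref{LemSplit}(c). Hence $D$ contains a rectangle. The loop $\varphi|_\zeta$ lies in $Z$ and is null-homotopic in $Y$. By~(T1) for $Y$, proved above, it is null-homotopic in $Z$. We can thus redefine $\varphi$ on $D$ so that $\varphi(D)\subseteq Z$, contradicting the minimality of $m$. This proves the claim.

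It follows that $\Pi_\kappa$ is good, with $\nu(\Pi_\kappa)=d(\Pi_\kappa)/4$. Put
\[
E=n(\Sigma)+2s+W\quad\text{and}\quad\Delta=\sum_\kappa d(\Pi_\kappa),
\]
where $\kappa$ runs over the $s$ outer corners. Lemma~\ref{LemMain} yields
\[
S\leqslant2E\quad\text{and}\quad\Delta\leqslant4E.
\]
The boundary of the disc $\Pi_\kappa$ consists of $\kappa$, of $d(\Pi_\kappa)$ ends of rectangles, and of $d(\Pi_\kappa)+1$ corners of faces. So the length of $\kappa$ is at most the sum of the lengths of these ends and corners. An end has length at most $L=\max\{\ell(a),\ell(b)\}$. By Lemma~\ref{LemFaces}, a corner of a flat face has length at most $5c$, and all other corners of faces have total length at most $14cS+W$. Summing over $\kappa$, we obtain
\[
\ell(\Sigma)\leqslant L\Delta+5c(\Delta+s)+14cS+W\leqslant(4L+53c+1)E.
\]
Hence $Y$ satisfies~(T3), with the constant $c'=4L+53c+1$ and the function $\omega'(\sigma)=c'\big(2+\omega(\widetilde{\sigma})\big)$. \qed

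\begin{remark}
The argument gives no bound on the total number of rectangles, since flat faces contribute nothing to~\eqref{EqnEuler}. It bounds only the number that reach the outer corners, and this is all that~(T3) requires. For this reason equations of length four need not be avoided. They could not be avoided in $P$, where $[f^x,f']=1$ for all $x\in P$ and $f,f'\in\bbZ^2$.
\end{remark}

\subsection{Proof of Theorem~\ref{ThmExact}}\label{SecExactProof}

The group $G(X_0)$ is countable. List all triples $(i,j,g)$ with $i\neq j$ and $g\in G(X_0)$ as $(i_t,j_t,g_t)$ for $t=1,2,\dots$. We define tame models $X_0\subseteq X_1\subseteq\cdots$, starting from Lemma~\ref{LemFree}. If the image of $g_t$ in $G(X_{t-1})$ lies in $H_{i_t}H_{j_t}$, let $X_t=X_{t-1}$. Otherwise, let $X_t$ be the model given by Proposition~\ref{PropStep} for this image and the subgroups $H_{i_t}$ and $H_{j_t}$.

Let $G$ be the direct limit of the epimorphisms $G(X_0)\to G(X_1)\to\cdots$. By construction, $G=H_iH_j$ for all $i\neq j$. Two elements of $G(X_0)$ with the same image in $G$ already have the same image in some $G(X_t)$. Hence~(T1) shows that every $H_i$ embeds in $G$, and~(T2) shows that $H_i\cap H_j=1$ in $G$ for $i\neq j$. \qed

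%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Simple groups and applications}\label{SecSimple}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The passage from Theorem~\ref{ThmExact} to Theorem~\ref{ThmMain} rests on the following observation.

\begin{lemma}\label{LemSimple}
Let $T_1,T_2,T_3$ be subgroups of a group $G$ that are Tarski monsters as in Theorem~$\ref{ThmTarski}$, for distinct primes $q_1,q_2,q_3$. Suppose that $G=T_kT_l$ whenever $k\neq l$. Then the following statements hold.
\begin{enumerate}[{\rm(a)}]
\item $G$ is simple.
\item If $G=HT_k$ is an exact factorization for at least two values of $k$, then $H$ is maximal in $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N$ be a nontrivial normal subgroup of $G$, and take $1\neq t_1t_2\in N$ with $t_1\in T_1$ and $t_2\in T_2$. In $G/N$ the elements $t_1$ and $t_2^{-1}$ have the same image, whose order divides both $q_1$ and $q_2$. Hence $t_1,t_2\in N$. One of them is nontrivial, say $t_1$, and then $T_1\leqslant N$ as $T_1$ is simple. Since $G=T_1T_2=T_1T_3$, the group $G/N$ is a quotient of both $T_2$ and $T_3$. Its exponent divides both $q_2$ and $q_3$, so $N=G$. This proves~(a).

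For~(b), note that $H\neq G$, and suppose that $H<M<G$. If $G=HT_k$ is exact, then $M=H(M\cap T_k)$. So $M\cap T_k$ is a nontrivial proper subgroup of $T_k$, and $|M:H|=|M\cap T_k|=q_k$. This cannot hold for two values of $k$.
\end{proof}

\subsection{Proof of Theorem~\ref{ThmMain}}

Add to the given family three Tarski monsters $T_1,T_2,T_3$ for distinct large primes. They are countable, and they are flexible by Example~\ref{ExTarski}. Let $G$ be the group given by Theorem~\ref{ThmExact} for the enlarged family. By Lemma~\ref{LemSimple}, $G$ is simple and each $H_i$ is maximal in $G$. \qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~$\ref{CorProblem}$]
Let $C$ be a countable group. Apply Theorem~\ref{ThmMain} to the family consisting of two copies of $P$, two Tarski monsters, and $C*\bbZ*\bbZ$. These groups are flexible by Examples~\ref{ExP}--\ref{ExTarski}. The resulting simple group $G$ contains $C$ and has the required factorizations, and it is finitely generated because $P$ is.

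Moreover, $G$ contains a nonabelian free group, and hence a free group of infinite rank. So $G$ is not polycyclic-by-finite, satisfies neither the maximal nor the minimal condition, and does not have finite rank. The factorization into copies of $P$ answers parts~(a) and~(c) of Problem~\ref{PrbMain}. The factorization into Tarski monsters answers both questions in part~(b).
\end{proof}

\begin{proof}[Proof of Corollary~$\ref{CorTriple}$]
For a finitely generated group $D$, apply Theorem~\ref{ThmMain} to three copies of $P$ together with $D*\bbZ*\bbZ$. This gives a countable simple group that contains $D$ and has the three required factorizations. There are $2^{\aleph_0}$ isomorphism types of finitely generated groups, while a countable group has only countably many finitely generated subgroups. Hence $2^{\aleph_0}$ isomorphism types of simple groups arise.

Finally, let $x,y$ be a basis of $\bbZ^2$, and let $z$ generate the complement $\bbZ$ in~\eqref{EqnP}. Each element of $P$ is uniquely of the form $x^{n_1}y^{n_2}z^{n_3}$. Since $G=AB$ is exact, we may take $g_1,g_2,g_3$ and $g_4,g_5,g_6$ to be the copies of $x,y,z$ in $A$ and in $B$, respectively.
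\end{proof}

\begin{proof}[Proof of Corollary~$\ref{CorRegular}$]
Apply Theorem~\ref{ThmMain} to $H,R_1,R_2,\dots$, and let $G$ act on the cosets of $H$. The action is faithful because $G$ is simple, and primitive because $H$ is maximal. Each $R_i$ is regular because the factorization $G=HR_i$ is exact.
\end{proof}

\end{document}
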